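\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{question}[subsubsection]{Question}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Hom}{\operatorname{Hom}}
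\newcommand{\Maps}{\operatorname{Maps}}
\newcommand{\ab}{{\operatorname{ab}}}
\newcommand{\hs}{\mathbin{\#}}

\begin{document}

\title[Hurwitz spaces in bad characteristic]{Components of Hurwitz spaces
in bad characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Coverings of degree divisible by $p$}
Let $k$ be an algebraic closure of $\FF_p$ and let $G$ be a finite group.
Consider the tamely ramified $G$-coverings $Y\to X$ of smooth projective
curves over $k$, with $Y$ connected. They are parametrized by a smooth stack,
and we wish to list its irreducible components.

Over $\CC$ the list is known once $X$ is complicated enough. \'Etale coverings
of curves of large genus are classified by their class in the Schur multiplier
$H_2(G)=H_2(G,\ZZ)$, by Livingston \cite{Liv} and Dunfield--Thurston
\cite{DT}. Coverings of the line with many branch points of each kind are
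classified by a lifting invariant, by the theorem of Conway--Parker and
Fried--V\"olklein \cite{FV,Wood1}. If $p\nmid|G|$, admissible coverings provide
a smooth proper model and the same lists hold over $k$. This way of passing to
characteristic $p$ goes back to Fulton \cite{Fulton} and Deligne--Mumford
\cite{DM}.

If $p$ divides $|G|$, a family of tame coverings can have an inseparable
limit. Abramovich \cite{Ab} described such limits as torsors over twisted
curves when the Sylow $p$-subgroup is normal of order $p$, and asked about
other groups, especially those of order divisible by $p^2$. Proper moduli
spaces in degree $p$ were then constructed by Abramovich--Romagny \cite{AR} and
Hippold \cite{Hip}. One cannot expect such spaces to carry the complex list
over unchanged: for $G=(\ZZ/p)^2$ and large genus there are $p$ components over
$\CC$ and one over $k$. What is known about components concerns special
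situations. The $p$-adic monodromy theorems of Ekedahl \cite{Ek} and
Achter--Pries \cite{AP1,AP2} apply to abelian and dihedral groups, Bouw and
Wewers \cite{Bouw,BoW} studied certain coverings with four branch points, and
Christ--He--Tyomkin \cite{CHT} proved irreducibility for simply branched
coverings.

Here we find the components for all \emph{$p$-solvable} groups, those in which
every composition factor has order $p$ or order prime to $p$. This includes all
solvable groups and all groups with a normal Sylow $p$-subgroup, whatever power
of $p$ divides the order. The answer is the complex one with the $p$-part of
the Schur multiplier removed.

Our first result says that in large genus the components of the stack of
connected \'etale $G$-coverings over $k$ are in bijection with the prime-to-$p$
part of $H_2(G)$ (Theorem \ref{Th:genus}). For an \emph{arbitrary} finite group
we prove the same classification up to the addition of handles (Theorem
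\ref{Th:stable}). Our second result is a Conway--Parker theorem in
characteristic $p$: tame coverings of the line with many branch points in each
class are classified by the lifting invariant modulo its $p$-part (Theorem
\ref{Th:line}). There we require that mutually inverse classes occur equally
often, up to a bounded error; this is no condition if each class is its own
inverse. As a consequence, the large $q$ count behind the non-abelian
Cohen--Lenstra moments of quadratic function fields \cite{BW,Wood2} remains
valid when the characteristic divides the order of the group (Corollary
\ref{Cor:count}).

The main difficulty is that a covering need not survive when $X$ acquires a
node. Lifts of a covering along a $p$-group are counted by a $p$-rank. This can
drop at the boundary, and by Raynaud \cite{Ray} it need not be maximal even
over the generic curve. We measure its shortfall by a non-negative integer
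which cannot increase when a handle, or a pair of opposite branch points, is
added. So it is eventually constant, and from then on no covering is lost. It
remains to decide when two components become equal after such additions, and
this is done by transfer to subgroups of order prime to $p$.

We do not remove the handles for groups that are not $p$-solvable, and our
bounds are not effective; see Section \ref{Sec:questions}.

\subsection{Borrowed ideas}
The pigeonhole arguments are those of \cite{FV} and \cite{DT}. Counting lifts
by Hasse--Witt invariants is standard, see \cite{PS}. Comparing curves by
deformation after attaching further curves is in the spirit of Koll\'ar--Tian
\cite{KT}. The exact complex in Lemma \ref{Lem:Hall} is that of Dress
\cite{Dress}.

\section{Tame coverings and their degenerations}

\subsection{Components}\label{Sec:components}
Let $W$ be the ring of Witt vectors of $k$ and fix an embedding $W\subset\CC$.
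It matches the roots of unity of order prime to $p$ in $k$ and in $\CC$, so the
inertia at a tame branch point is given by a conjugacy class in either
characteristic. A \emph{$p'$-group} or \emph{$p'$-element} is one of order
prime to $p$, and $B_{p'}$ is the prime-to-$p$ part of a finite abelian group
$B$.

A \emph{palette} for $G$ is a finite set of colors $i$, with an involution
$i\mapsto i^*$ and conjugacy classes $C_i$ of $p'$-elements satisfying
$C_{i^*}=C_i^{-1}$. Classes may be repeated or trivial, so a palette for $G$
gives one for each quotient of $G$.

\begin{definition}
A \emph{covering} is an admissible $G$-covering $Y\to X$ of a connected proper
nodal curve with colored marked points, such that all stabilizers are
$p'$-groups and the inertia at a point of color $i$ lies in $C_i$. Thus $Y$ is
a $G$-torsor on the balanced twisted curve $\cX=[Y/G]$, as in \cite{ACV}. The
covering is \emph{connected} if $Y$ is. Its \emph{type} consists of the
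arithmetic genus $g$ of $X$ and the numbers $n_i$ of marked points of each
color. Points of one color are not ordered, and $X$ need not be stable.
\end{definition}

Since $G$-torsors deform uniquely, the stack of coverings is \'etale over the
stack of twisted curves. The latter is smooth over $W$, and nodes can be
smoothed independently \cite{Olsson}. So the stack of coverings is smooth over
$W$, and the coverings of smooth curves are dense in its fibers. By a
\emph{component} we mean an irreducible component of the fiber over $k$. Each
covering over $k$, nodal or not, lies on exactly one component, and there are
finitely many components of each type. We write $\cS=\cS(G)$ for the set of
components whose coverings are connected.

A connected component of the stack over $W$ which meets the special fiber has a
$W$-point, so its generic fiber is geometrically connected. Hence the smooth
complex lifts of the coverings on a given component all have the same
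topological type.

\subsection{Gluing}
Let $T\in\cS$ and let $T'$ be any component. Take coverings $Y\to X$ in $T$ and
$Y'\to X'$ in $T'$, with $X,X'$ smooth, and points $y\in Y$, $y'\in Y'$ away
from the markings. Identify $\sigma y$ with $\sigma y'$ for all $\sigma\in G$.
The result lies on a component $T\hs T'\in\cS$ which is independent of the
choices. Indeed the pairs $(Y,y)$ form an irreducible family, and a
simultaneous translation of $(y,y')$ brings $y'$ into any given component of
$Y'$. In the same way, identifying two free orbits of $Y$ gives a well defined
component $hT\in\cS$. We call this \emph{adding a handle}.

Let $u_i$ be the covering of $\PP^1$ with two marked points, of colors $i$ and
$i^*$, induced from the cyclic group generated by an element of $C_i$. We call
it a \emph{pair}, and write $u_iT=T\hs u_i$.

These operations can also be performed on nodal coverings, since the old nodes
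can be smoothed. It follows that they commute and that $\#$ is associative. We
will also use that a deformation of the covering over a subcurve of $X$, with
the nodes kept as marked points, extends to the whole covering after a finite
\'etale base change, over which the gluing data extend. A \emph{tail} is a
connected subcurve meeting the rest of the curve in one node.

Put $\lambda=\lfloor\log_2|G|\rfloor$.

\begin{lemma}\label{Lem:remove}
Let $Y\to X$ be a connected covering. Suppose $X$ is obtained from a connected
curve $X'$ by $\lambda+1$ steps, each of which glues two points of $X'$ or
attaches some tails to $X'$, and that $Y$ is unramified at the new nodes. Then
one of the steps can be omitted without disconnecting $Y$.
\end{lemma}

{\bf Proof.} Each step adds a free factor to the fundamental group of the
twisted curve. The successive monodromy groups form a chain of $\lambda+2$
subgroups of $G$, so one of the steps does not enlarge the group. \qed

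\subsection{Kernels of order prime to $p$}

\begin{lemma}\label{Lem:tame}
Let $M\subset G$ be a normal $p'$-subgroup, $T$ a component for $G$, and $\bar
T$ the component for $G/M$ containing the quotients $Y/M$. Then every covering
in $\bar T$ is the quotient of a covering in $T$. The same holds if some colors
are merged in passing to $G/M$.
\end{lemma}

{\bf Proof.} Both $T$ and $\bar T$ are generically finite over the same stack
of marked curves, so $T$ dominates $\bar T$. A given covering in $\bar T$ is
therefore the special fiber of a family $\bar Y$ over a discrete valuation ring
whose generic fiber is $Y_\eta/M$, with $Y_\eta$ a smooth covering in $T$. As
$p\nmid|M|$, Abhyankar's lemma and purity show that, after a finite base
change, the normalization of $\bar Y$ in $Y_\eta$ is an admissible $M$-covering
of $\bar Y$; compare \cite{ACV}. The group $G$ acts on this normalization, with
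stabilizers of order prime to $p$. \qed

\medskip
Consider a topological $G$-covering of a closed oriented surface, branched at
marked points, together with disjoint circles avoiding these points. We call it
\emph{decomposed} if the monodromy group over each complementary piece is a
$p'$-group. We call a component \emph{elementary} if it contains a covering
whose monodromy group over each irreducible component of the normalization of
$X$ is a $p'$-group.

\begin{lemma}\label{Lem:decomposed}
A decomposed covering determines an elementary component, by pinching the
circles and reducing modulo $p$. This component depends only on the oriented
homeomorphism type, and does not change if circles are added. Every elementary
component arises in this way. In particular, if $G$ is a $p'$-group, the
components correspond bijectively to the topological types.
\end{lemma}

{\bf Proof.} For a $p'$-group, the stack of admissible coverings of stable
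curves is smooth and proper over $W$ \cite{ACV}. The coverings glued from such
pieces along a fixed dual graph are again parametrized by a smooth proper
stack, since the gluing data are finite and \'etale. Its fibers over $k$ and
over $\CC$ thus have the same connected components \cite[4.17]{DM}, and over
$\CC$ these are the topological types. Adding circles amounts to passing to a
boundary stratum. Unstable pieces are treated by adding unramified marked
points. \qed

\subsection{Kernels of order a power of $p$}
Let $V\subset G$ be a normal elementary abelian $p$-subgroup and $\bar G=G/V$.
The group $V$ acts freely on any covering $Y$, so $Y$ and $Y/V$ are torsors on
the same twisted curve. Let $\bar Y$ be a connected $\bar G$-covering over an
algebraically closed field of characteristic $p$, with monodromy
$\bar\rho:\pi_1(\cX)\to\bar G$. Put
$$z(\bar Y)=\dim_{\FF_p}Z^1(\pi_1(\cX),V).$$
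For a $p'$-element $\sigma$, write its eigenvalues on $V\otimes k$ as
$e^{2\pi\sqrt{-1}\,\alpha}$ with $0\le\alpha<1$, and let $\age(\sigma)$ be the
sum of the $\alpha$. Then
$$\age(\sigma)+\age(\sigma^{-1})=\dim V/V^\sigma .$$
The \emph{defect} of $\bar Y$ is
$$d(\bar Y)\ =\ g\dim V+\sum_i n_i\age(C_i)-z(\bar Y).$$
The defect $d(\bar T)$ of $\bar T\in\cS(\bar G)$ is that of its geometric
generic covering.

\begin{lemma}\label{Lem:defect}\
\begin{enumerate}
\item The defect is a non-negative integer.
\item The defect of a covering does not change when two free orbits are glued,
or when a pair is attached.
\item For $\bar Y$ in $\bar T$ we have $d(\bar Y)\ge d(\bar T)$, with equality
on a dense open set. If $d(\bar Y)=d(\bar T)$, then every component for $G$
lying over $\bar T$ contains a lift of $\bar Y$.
\end{enumerate}
In particular $d(h\bar T)\le d(\bar T)$ and $d(u_i\bar T)\le d(\bar T)$.
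\end{lemma}

{\bf Proof.} Regard $V$ as an \'etale sheaf on $\cX$, put $E=V\otimes\cO_\cX$,
and consider the Artin--Schreier sequence
$$0\longrightarrow V\longrightarrow E\xrightarrow{1-F}E\longrightarrow0.$$
We have $H^2(\cX,E)=0$. On the finite dimensional spaces $H^j(\cX,E)$ the map
$1-F$ is onto, and its kernel has $\FF_p$-dimension at most $h^j(E)$. Hence
$H^2(\cX,V)=0$ and $\dim H^1(\cX,V)\le h^1(E)$. The vanishing shows that
$\bar\rho$ lifts to $G$, so it has exactly $p^{z(\bar Y)}$ lifts.

Since $\bar Y$ is connected, $h^0(E)=\dim V^{\bar G}$, and so
$$z(\bar Y)=\dim H^1(\cX,V)+\dim V-\dim V^{\bar G}\ \le\ \dim V-\chi(E).$$
The bundle $E$ has degree $0$. For smooth $X$, Riemann--Roch on $\cX$ gives
$\chi(E)=(1-g)\dim V-\sum n_i\age(C_i)$. (The opposite convention for inertia
replaces $\age(\sigma)$ by $\age(\sigma^{-1})$ everywhere, which is harmless.)
This proves (1) for smooth $X$, and the nodal case will follow from (3).

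The operations in (2) replace $\pi_1(\cX)$ by its free product with
$\widehat\ZZ$ or with $\langle\sigma\rangle$, where $\sigma\in C_i$. They raise
$z$ by $\dim V$ or by $\dim V/V^\sigma$ respectively, and raise the other terms
of $d$ by the same amount.

For (3), the number of lifts is constructible on $\bar T$, hence constant on a
dense open set. Join $\bar Y$ to the generic point of $\bar T$ by a complete
discrete valuation ring. Torsors on the special fiber of the resulting twisted
curve extend uniquely, and connected ones have connected geometric generic
fiber. Thus the specialization map of fundamental groups is onto, and distinct
lifts of $\bar\rho$ give distinct lifts on the geometric generic fiber. This is
the inequality. In case of equality, every lift on the geometric generic fiber
arises in this way. Finally, a component for $G$ lying over $\bar T$ is \'etale
over it, so it contains one of these generic lifts, and hence its
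specialization. \qed

\section{Splitting off handles and pairs}

\subsection{The splitting}
The following is the step that replaces properness.

\begin{proposition}\label{Prop:split}
Let $G$ be $p$-solvable. Fix a palette and an integer $b\ge0$. There is an $N$
with the following property. Let $T\in\cS(G)$ have type $(g,(n_i))$, with
$|n_i-n_{i^*}|\le b$ for all $i$.
\begin{enumerate}
\item If $g\ge N$, then $T=hT'$ for some $T'\in\cS(G)$.
\item If $n_i\ge N$, then $T=u_iT'$ for some $T'\in\cS(G)$.
\end{enumerate}
\end{proposition}

Note that $T'$ again satisfies the bound $b$, so the statement can be iterated.

\medskip
{\bf Proof.} We use induction on $|G|$. For the trivial group there is one
component of each type. Otherwise let $M$ be a minimal normal subgroup. It is
either a $p'$-group or an elementary abelian $p$-group. Let $\bar T$ be the
image of $T$ for $\bar G=G/M$, with the same colors.

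\medskip
\emph{Case 1: $M$ is a $p'$-group, and $g$ is large.} By induction $\bar
T=h^{(\lambda+1)|G|}\bar T'$. A trivial covering of a smooth curve degenerates
to a trivial covering of a rational nodal curve. So $\bar T$ contains a
covering of a curve with $\lambda+1$ smooth tails of genus $|G|$, trivial over
each tail. By Lemma \ref{Lem:tame} it is the quotient of a covering in $T$.
Over each tail the latter has monodromy in $M$, and may be ramified at the
node.

Consider the topological type of the covering over one tail. Cut the surface
along $|G|$ disjoint meridians, and let $\gamma_1,\dots,\gamma_{|G|}$ be
standard loops in the resulting planar surface, going around one copy of each
meridian. Two of the $|G|+1$ partial products of the $\gamma_j$ have the same
monodromy. So some product $\gamma_{j+1}\cdots\gamma_{j'}$ has trivial
monodromy, and it is represented by a non-separating circle. By Lemma
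\ref{Lem:decomposed} we can pinch this circle in characteristic $p$. Doing so
on each tail, we obtain a covering in $T$ with $\lambda+1$ unramified nodes
which together do not separate the base. Lemma \ref{Lem:remove} gives $T=hT'$.

\medskip
\emph{Case 2: $M$ is a $p'$-group, and $n_i$ is large.} Let $e$ be the order of
$\sigma\in C_i$, and $s=2e|G|$. By induction $\bar T=u_i^{(\lambda+1)s}\bar
T'$. Collecting the pairs in groups of $s$, we find in $\bar T$ a covering of a
curve with $\lambda+1$ smooth rational tails, each carrying $s$ pairs of marked
points and having monodromy group $\langle\bar\sigma\rangle$. Lift it to $T$ by
Lemma \ref{Lem:tame}. Over each tail the monodromy lies in a conjugate of the
$p'$-group $M\langle\sigma\rangle$.

Among the branch cycles of color $i$ on one tail, some element occurs $e$
times. Braid moves bring these $e$ cycles together unchanged, and their product
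is $1$. Do the same with $e$ of the remaining cycles, of color $i^*$. By Lemma
\ref{Lem:decomposed} we can split off these two groups of points as new tails,
attached at unramified nodes. Call the coverings over them $B_i$ and $B_{i^*}$.
Up to isomorphism, they are induced from the cyclic coverings with branch
cycles $(\sigma,\dots,\sigma)$ and $(\sigma^{-1},\dots,\sigma^{-1})$.

We obtain $\lambda+1$ such couples, so Lemma \ref{Lem:remove} gives $T=T''\hs
B_i\hs B_{i^*}$ with $T''\in\cS(G)$. The cyclic covering with $e$ branch cycles
$\sigma$ and $e$ branch cycles $\sigma^{-1}$ degenerates both to the union of
$B_i$ and $B_{i^*}$ and to a union of $e$ pairs. Hence $T=u_i^eT''$.

\medskip
\emph{Case 3: $M=V$ is a $p$-group.} List $h$ and the distinct pairs as
$t_1,\dots,t_r$, and write $t^a=t_1^{a_1}\cdots t_r^{a_r}$ for $a\in\NN^r$. By
induction, every element of $\cS(\bar G)$ satisfying the bound $b$ has the form
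$t^a\bar T_0$, where $\bar T_0$ belongs to a fixed finite subset of $\cS(\bar
G)$.

For each $\bar T_0$, the function $a\mapsto d(t^a\bar T_0)$ is non-increasing
and has values in $\NN$, by Lemma \ref{Lem:defect}. It takes finitely many
values, and by Dickson's lemma each of its sublevel sets has finitely many
minimal elements. So there is an $N_1$ such that, whenever $a_j\ge N_1$,
lowering $a_j$ by $\lambda+1$ does not change the defect.

If $g$ or $n_i$ is large, so is the corresponding exponent $a_j$. We may then
write
$$\bar T=t_j^{\lambda+1}\bar T',\qquad d(\bar T)=d(\bar T').$$
Take a covering in $\bar T'$ of defect $d(\bar T')$, and perform the operation
$t_j$ on it $\lambda+1$ times, without smoothing. By Lemma \ref{Lem:defect}(2)
the result $\bar Y$ has defect $d(\bar T)$. By Lemma \ref{Lem:defect}(3), $T$
contains a lift $Y$ of $\bar Y$. It is a torsor on the same twisted curve. So
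it is unramified at the new nodes, and its restriction to a tail carrying a
pair is again a pair. Lemma \ref{Lem:remove} now gives $T=t_jT'$. \qed

\section{Curves of large genus}

In this section the palette is empty, and we only use coverings which are
unramified at the nodes, that is, $G$-torsors on nodal curves. A complex
$G$-torsor on $X$ has a class in $H_2(G)$, the image of the fundamental class
of $X$. By Section \ref{Sec:components} this defines an invariant $\iota(T)\in
H_2(G)$ of components over $k$. It is additive for $\#$ and is not changed by
$h$. We use the following topological theorem \cite{Liv}, \cite[\S6]{DT}:
\emph{for a finite group $S$ and all large $g$, the class in $H_2(S)$ is a
bijection from the topological types of connected $S$-torsors on a surface of
genus $g$ to $H_2(S)$.}

\subsection{Coverings up to handles}
Let $G$ be any finite group. Let $\Omega(G)$ be the quotient of $\cS(G)$ by the
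relation $T\sim hT$. It is a commutative semigroup under $\#$, which we write
additively. Choose a connected torsor on a rational nodal curve, and let $T_0$
be its component. For any $G$-torsor $Y$ on a connected nodal curve $X$, let
$[Y]\in\Omega(G)$ be the class of $T_0\hs Y$. It is constant in connected
families.

Let $Y_1,\dots,Y_s$ be the restrictions of $Y$ to the components of the
normalization of $X$. For $T\in\cS$ we can build $T\hs Y$ by attaching the
$Y_j$ one at a time along a spanning tree, and then gluing the remaining nodes.
So $T\hs Y$ is $T\hs Y_1\hs\cdots\hs Y_s$ with some handles added. Attaching
the trivial torsor on $\PP^1$ does nothing. It follows that $T_0$ is a neutral
element, that $[Y]$ is the class of the component of $Y$ when $Y$ is connected,
and that
\begin{equation}\label{Eq:sum}
[Y]=[Y_1]+\cdots+[Y_s],\qquad [Y_j]=0\ \text{ if $Y_j$ is a torsor on
$\PP^1$.}
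\end{equation}

For a subgroup $S\subset G$ we obtain additive maps
$$\ind:\Omega(S)\to\Omega(G),\qquad \res:\Omega(G)\to\Omega(S).$$
The first is induction of torsors. The second sends a connected torsor $Y\to X$
to the $S$-torsor $Y\to Y/S$. Both are well defined by (\ref{Eq:sum}). Under
$\iota$ they correspond to the natural map and to the transfer in homology.

\begin{lemma}\label{Lem:pullback}
The map $\ind\circ\res$ is multiplication by $[G:S]$.
\end{lemma}

{\bf Proof.} Let $Y\to X$ be connected, with $X$ smooth. The map $f:X'=Y/S\to
X$ is \'etale of degree $m=[G:S]$, and $f^*Y$ is induced from $Y\to X'$. So we
must show that $[f^*Y]=m[Y]$.

Let $\varphi:X'\to\PP^1$ be given by two general sections of a line bundle of
large degree. The map $(f,\varphi):X'\to X\times\PP^1$ is unramified, and
birational onto its image $D$. A base point of the pencil, a triple point of
$D$, or a tangency of two branches of $D$ over a given point of $X$ imposes two
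conditions on the sections. As that point moves in one parameter, none of these
occurs. So $D$ is nodal, with normalization $X'$.

We have $\cO(D)=A\boxtimes\cO(m)$, with $A$ of large degree on $X$. Hence $D$
is linearly equivalent to a nodal curve $D_0$ consisting of $m$ curves
$X\times\{t\}$ and $\deg A$ curves $\{x\}\times\PP^1$. The nodal members of
$|D|$ are connected, and form an open subset of a projective space. Pull $Y$
back to $X\times\PP^1$ and restrict it to them. By (\ref{Eq:sum}),
$$[f^*Y]=[Y|_D]=[Y|_{D_0}]=m[Y].\qed$$

\begin{lemma}\label{Lem:pgroup}
If $P$ is a $p$-group, then $\Omega(P)=0$.
\end{lemma}

{\bf Proof.} Let $X$ be the geometric generic curve of genus $g$. Since $\dim
H^1(X,\FF_p)\le g$, there are at most $|P|^g$ homomorphisms $\pi_1(X)\to P$. An
irreducible rational curve with $g$ nodes has exactly $|P|^g$ of them, and the
specialization map is onto. So every $P$-torsor on $X$ specializes to the
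rational curve. Every component contains a torsor on $X$, so its class is $0$
by (\ref{Eq:sum}). \qed

\begin{theorem}\label{Th:stable}
For every finite group $G$, the invariant $\iota$ induces an isomorphism
$$\Omega(G)\ \simeq\ H_2(G)_{p'}.$$
That is, the classes of connected \'etale $G$-coverings in characteristic $p$
are exactly the elements of $H_2(G)$ of order prime to $p$, and two coverings
with the same class lie on the same component after suitable numbers of handles
are added.
\end{theorem}

{\bf Proof.} Let $S_\ell$ be a Sylow $\ell$-subgroup of $G$. By Lemmas
\ref{Lem:pullback} and \ref{Lem:pgroup}, $\Omega(G)$ is killed by $[G:S_p]$. So
it is a group, and $\iota$ has values in $H_2(G)_{p'}$.

For $\ell\ne p$, Lemma \ref{Lem:decomposed} and the topological theorem give
$\Omega(S_\ell)\simeq H_2(S_\ell)$. As $H_2(S_\ell)$ maps onto the $\ell$-part
of $H_2(G)$, the image of $\iota$ is all of $H_2(G)_{p'}$. If $\iota(x)=0$,
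then the restriction of $x$ to $S_\ell$ has invariant $0$, so it vanishes.
Lemma \ref{Lem:pullback} then shows that $[G:S_\ell]\,x=0$ for every prime
$\ell$, including $p$. Hence $x=0$. \qed

\subsection{The components}
For $p$-solvable groups no handles are needed.

\begin{theorem}\label{Th:genus}
Let $G$ be a $p$-solvable group. For all large $g$, the invariant $\iota$ is a
bijection from the irreducible components of the stack of connected \'etale
$G$-coverings of smooth curves of genus $g$ over $k$ to $H_2(G)_{p'}$.
\end{theorem}

{\bf Proof.} Let $\cS_g$ be the finite set of these components. By Proposition
\ref{Prop:split}, the map $h:\cS_g\to\cS_{g+1}$ is onto for large $g$. It is
therefore bijective for all sufficiently large $g$, and then $\cS_g$ is
identified with the direct limit $\Omega(G)$. Now apply Theorem
\ref{Th:stable}. \qed

\medskip
Thus, in large genus, a component of the complex stack contains coverings with
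\'etale good reduction at $p$ exactly when its class has order prime to $p$,
and their reductions then form one irreducible family.

\begin{example}
We have $H_2(S_4)=\ZZ/2$. The stack of connected \'etale $S_4$-coverings of
curves of large genus has two components in characteristic $3$, as it has over
$\CC$, and is irreducible in characteristic $2$. For a $p$-group the stack in
characteristic $p$ is always irreducible in large genus.
\end{example}

\section{The projective line}

In this section $G$ is $p$-solvable, and $c$ is a union of conjugacy classes of
$p'$-elements which generates $G$ and is closed under inversion. The colors are
the classes in $c$, all curves $X$ have genus $0$, and $\cS$ consists of the
components of genus $0$. Since $\mathrm{PGL}_2$ is connected, these are also
the components of the Hurwitz stack of a fixed line. For the sake of induction
we allow $1\in c$.

\subsection{The lifting invariant}
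We recall the invariant in the form given in \cite{Wood1}. Let $U$ be the group
with generators $[\sigma]$, for $\sigma\in c$, and relations
$[\sigma][\tau][\sigma]^{-1}=[\sigma\tau\sigma^{-1}]$. The kernel $A$ of $U\to
G$ is central, and $U^\ab=\ZZ^{c/G}$. So there is an exact sequence
$$H_2(G)\longrightarrow A\xrightarrow{\ \deg\ }\ZZ^{c/G}\longrightarrow
G^\ab\longrightarrow0.$$
The image of $H_2(G)$ is the torsion subgroup of $A$, and is denoted
$H_2(G,c)$. Let $\Lambda$ be the quotient of $A$ by its $p$-primary torsion,
and $\Lambda_n$ the set of elements of degree $n=(n_C)$.

A homomorphism $\psi:A\to\QQ/\ZZ$ amounts to a central extension $\tilde G$ of
$G$ by $\QQ/\ZZ$, together with lifts $\hat\sigma$ of the elements of $c$
compatible with conjugation. The class of $\tilde G$ in
$H^2(G,\QQ/\ZZ)=\Hom(H_2(G),\QQ/\ZZ)$ is the one induced by $\psi$. Thus $\psi$
factors through $\Lambda$ if and only if this class has order prime to $p$.

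A complex covering with branch cycles $\sigma_1,\dots,\sigma_r$ has the
\emph{lifting invariant} $[\sigma_1]\cdots[\sigma_r]\in A$, which depends only
on its topological type. By Section \ref{Sec:components} we obtain an invariant
$\inv(T)\in\Lambda$ of components over $k$. It is additive for $\#$, and its
degree is the type of $T$.

Since $G$ is $p$-solvable, it has a $p'$-subgroup $L$ whose index is a power of
$p$, and every $p'$-subgroup is conjugate into $L$ \cite[Ch.~6]{Gor}.

\begin{lemma}\label{Lem:Hall}\
\begin{enumerate}
\item Let $D$ be a torsion abelian group without $p$-torsion. Let $\mu$ be a
$D$-valued function on the $p'$-elements of $G$ which is invariant under
conjugation and is a homomorphism on each $p'$-subgroup. Then $\mu$ extends to
a homomorphism $G\to D$.
\item Let $R$ be a $G$-set with an equivariant map onto the set of
$p'$-elements, whose fibers $R_a$ are $\QQ/\ZZ$-torsors, the two actions
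commuting. Suppose that for each $p'$-subgroup $L'$ the set
$R_{L'}=\coprod_{a\in L'}R_a$ is a central extension of $L'$ by $\QQ/\ZZ$,
compatibly with inclusions and with the action of $G$. Suppose also that $a\in
L'$ acts on $R_{L'}$ as conjugation by the elements of $R_a$. Then there are a
central extension $\tilde G$ of $G$ by $\QQ/\ZZ$, with class of order prime to
$p$, and a $G$-equivariant map $\theta:R\to\tilde G$ which is an isomorphism of
extensions over each $p'$-subgroup.
\end{enumerate}
\end{lemma}

{\bf Proof.} The index $[G:L]$ is invertible on $D$. Averaging over the first
variable is a $G$-equivariant contraction of the complex
$$0\to D\to\Maps(G/L,D)\to\Maps((G/L)^2,D)\to\cdots,$$
so the complex stays exact after applying $H^j(G,-)$. By Shapiro's lemma,
$H^j(G,\Maps((G/L)^m,D))$ consists of the equivariant families of classes in
$H^j(\,\cdot\,,D)$ of the stabilizers of the points of $(G/L)^m$. For $j=1$,
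exactness at $m=1$ gives (1).

For (2), let $D$ be the prime-to-$p$ part of $\QQ/\ZZ$. On $p'$-groups it has
the same $H^1$ and $H^2$ as $\QQ/\ZZ$. The classes of the extensions
$R_{xLx^{-1}}$ form an equivariant family, and agree on intersections. So they
come from $H^2(G,D)$. Let $\tilde G$ be the corresponding extension by
$\QQ/\ZZ$, and choose an isomorphism $\theta_L$ from $R_L$ to the preimage of
$L$ in $\tilde G$.

The hypothesis on conjugation makes $\theta_L$ equivariant for $L$. Translating
it by $x\in G$ therefore gives an isomorphism $\theta_{xL}$ over $xLx^{-1}$
which depends only on $xL$. The difference of $\theta_{xL}$ and $\theta_{yL}$
is a character of the stabilizer of $(xL,yL)$. These characters form an
equivariant cocycle, which is a coboundary by exactness for $j=1$ at $m=2$. So
after changing $\theta_L$ by a character of $L$, the $\theta_{xL}$ agree on
intersections. They glue to the required map. \qed

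\subsection{Words}
The proof of Lemma \ref{Lem:pullback} leaves genus $0$, so it is of no use
here. Instead we work directly with the elementary components, for which we
need a notation.

\begin{definition}
An element of $c$ is a \emph{word}, called a \emph{letter}, and is its own
\emph{value}. If $w_1,\dots,w_s$, with $s\ge0$, are words whose values generate
a $p'$-group, then $(w_1\cdots w_s)$ is a word. Its value is the product of the
values of its \emph{constituents} $w_j$. A word is \emph{closed} if its value
is $1$. We write ${}^xw$ for $w$ with all letters conjugated by $x\in G$.
\end{definition}

Read the letters as branch cycles at points on a line in a disc, and each pair
of brackets as a circle. Then a word describes a decomposed covering of the
disc, whose boundary monodromy is the value. Every decomposed covering of a
disc has such a description. By Lemma \ref{Lem:decomposed} a closed word $w$
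defines a component, also denoted $w$, and these are exactly the elementary
components. The component does not change under the following moves.
\begin{itemize}
\item[(W1)] Insert or erase a pair of brackets, provided the result is a word.
\item[(W2)] Conjugate the whole word, or permute its constituents cyclically.
\item[(W3)] In any bracket, replace adjacent constituents $u\,v$ by
${}^av\,u$, where $a$ is the value of $u$.
\end{itemize}
Indeed (W1) adds or removes a circle, while (W2) and (W3) come from a change of
base point or from a homeomorphism respecting the pieces. We also have two
rules for a subword $u$ of a closed word $w$.
\begin{itemize}
\item[(W4)] If $u$ is closed, and deleting it leaves $w'$, then $T\hs w=T\hs
w'\hs u$ for all $T\in\cS$.
\item[(W5)] If $u$ has value $a$, there is a word $v$ of value $a^{-1}$ such
that $w$ and $(uv)$ define the same component. This remains true when $u$ is
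replaced in both by another word of value $a$.
\end{itemize}
In (W4) the circle around $u$ is pinched to an unramified node. In (W5) the
word $v$ describes the complement of the disc of $u$.

\begin{lemma}\label{Lem:liftword}
Let $V\subset G$ be a normal $p$-subgroup, $\bar w$ a word for $G/V$, and $a\in
G$ a $p'$-element lifting its value. Then $\bar w$ lifts to a word of value
$a$.
\end{lemma}

{\bf Proof.} We use the Schur--Zassenhaus theorem. If $\bar w$ is the image of
a letter $\sigma$, then $a$ is conjugate to $\sigma$ under $V$, so $a\in c$.
Otherwise the values of the constituents generate a $p'$-group. It lifts
isomorphically to a subgroup of $G$, which can be chosen to contain $a$. Lift
the values of the constituents to this subgroup, and continue by induction on
the word. \qed

\begin{lemma}\label{Lem:values}
Every $p'$-element of $G$ is the value of a word.
\end{lemma}

{\bf Proof.} We use induction on $|G|$. Let $M$ be a minimal normal subgroup.
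If it is a $p$-group, apply Lemma \ref{Lem:liftword}. So let $M$ be a
$p'$-group, and let $Z$ be the set of values of words. It is invariant under
conjugation and meets each $p'$-subgroup in a subgroup. Any lift to $c$ of the
letters of a word for $G/M$ is a word. Hence, by induction, each $p'$-element
of $G$ can be written as $a=zm$ with $z\in Z$ and $m\in M$. If $M\subset Z$
then $a\in Z$, since $M\langle z\rangle$ is a $p'$-group, and we are done.

Otherwise $Z\cap M=1$, by minimality. Then $Z$ injects into $G/M$, because two
elements of $Z$ with the same image lie in a common $p'$-group. So $M$ commutes
with $c$, and is central. Moreover $m=\mu(a)$ is determined by $a$. The
function $\mu$ is invariant under conjugation and is a homomorphism on each
$p'$-subgroup. By Lemma \ref{Lem:Hall}(1) it extends to a homomorphism $G\to
M$. This kills the generating set $c$ and is the identity on $M$, which is
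absurd. \qed

\medskip
A \emph{Harbater--Mumford component} is one given by a word
$((\sigma_1\sigma_1^{-1})\cdots(\sigma_r\sigma_r^{-1}))$ in which the
$\sigma_j$ generate $G$. Attaching such a component to $T\in\cS$ amounts to
attaching $r$ pairs.

\begin{proposition}\label{Prop:inverse}
For every $T\in\cS$ there is a closed word $w$ such that $T\hs w$ is a
Harbater--Mumford component.
\end{proposition}

{\bf Proof.} First let $T$ be elementary, given by a closed word $v$. For any
word, define its mirror image by reversing it and inverting all letters, and
denote it by $v^*$. If $v=(v_1\cdots v_s)$, then (W1) turns $(vv^*)$ into
$$(v_1\cdots v_{s-1}\,(v_sv_s^*)\,v_{s-1}^*\cdots v_1^*).$$
By (W4) and induction on the word, attaching $(vv^*)$ to an element of $\cS$
amounts to attaching pairs. So if $R_0$ is any Harbater--Mumford component,
then $T\hs v^*\hs R_0=R_0\hs(vv^*)$ is one too.

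In general it thus suffices to make $T\hs w$ elementary. We use induction on
$|G|$, the trivial group being clear. Let $M$ be a minimal normal subgroup, and
$\bar T$ the image of $T$ for $G/M$. Choose a closed word $\bar w$ such that
$\bar T\hs\bar w$ is a Harbater--Mumford component.

If $M$ is a $p'$-group, lift $\bar w$ to a word $w_0$, of value $m\in M$. By
Lemma \ref{Lem:values} there is a word $w_1$ of value $m^{-1}$. Put
$w=(w_0w_1)$. The image of $T\hs w$ is $\bar T\hs\bar w\hs\bar w_1$, which is
elementary. By Lemma \ref{Lem:tame}, so is $T\hs w$.

If $M=V$ is a $p$-group, lift $\bar w$ to a closed word $w$ by Lemma
\ref{Lem:liftword}. The image of $T\hs w$ contains a covering $\bar Y$ made of
a trivial covering of a line with pairs attached. The fundamental group of its
twisted curve is the free product of the groups $\langle\bar\sigma_j\rangle$.
So $z(\bar Y)=\sum_j\dim V/V^{\bar\sigma_j}$, and $\bar Y$ has defect $0$. By
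Lemma \ref{Lem:defect}, $T\hs w$ contains a lift of $\bar Y$. Such a lift is
trivial over the line and cyclic over the tails, so $T\hs w$ is elementary.
\qed

\subsection{The components}
Let $K$ be the Grothendieck group of the commutative semigroup $\cS$. A closed
word $w$ has a class $[w]=[T\hs w]-[T]\in K$, independent of $T\in\cS$. By
Proposition \ref{Prop:inverse}, these classes generate $K$.

\begin{proposition}\label{Prop:K}
The homomorphism $\inv:K\to\Lambda$ is an isomorphism.
\end{proposition}

{\bf Proof.} \emph{Injectivity.} It suffices to show that every homomorphism
$\phi:K\to\QQ/\ZZ$ factors through $\inv$.

Let $u,u'$ be words with the same value $a$. Choose a word $v$ of value
$a^{-1}$, and put
$$u-u'\ =\ [(uv)]-[(u'v)]\ \in\ K.$$
This does not depend on $v$. Indeed, for a second choice $v'$, we can bracket
the closed word $(u\,v\,u'\,v')$ in two ways, and (W1), (W2), (W4) give
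$$[(uv)]+[(u'v')]=[(u'v)]+[(uv')].$$
By (W5), replacing a subword $u'$ by $u$ in any closed word changes its class
by $u-u'$.

For a $p'$-element $a$, let $R_a$ be the set of couples $(u,t)$, with $u$ a
word of value $a$ and $t\in\QQ/\ZZ$, where $(u,t)$ is identified with
$(u',t+\phi(u-u'))$. By Lemma \ref{Lem:values} this is a $\QQ/\ZZ$-torsor. We
identify $R_1$ with $\QQ/\ZZ$ by $(u,t)\mapsto\phi([u])+t$. When the values of
$u$ and $v$ generate a $p'$-group, set
$$(u,t)\cdot(v,t')=((uv),\,t+t').$$
This product is well defined by the substitution rule above, and associative by
(W1). So over each $p'$-subgroup we obtain a central extension by $\QQ/\ZZ$. By
(W2) the group $G$ acts on $R=\coprod R_a$ through conjugation of words. By
(W3) the last hypothesis of Lemma \ref{Lem:Hall}(2) holds.

Let $\theta:R\to\tilde G$ be given by that lemma, and put
$\hat\sigma=\theta(\sigma,0)$ for $\sigma\in c$. These lifts are compatible
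with conjugation, so they define a homomorphism $\psi:\Lambda\to\QQ/\ZZ$. By
induction on a word $w$, the element $\theta(w,0)$ is the product of the lifts
of its letters. For closed $w$ this says that $\phi([w])=\psi(\inv(w))$. Hence
$\phi=\psi\circ\inv$.

\medskip
\emph{Surjectivity.} Let $\psi:\Lambda\to\QQ/\ZZ$ vanish on the image of
$\inv$, and let $\tilde G$ and $\hat\sigma$ be the corresponding extension and
lifts. The product of the lifts of the letters of a closed word is $1$. Hence,
for any word, this product depends only on its value $a$; call it $s(a)$. By
Lemma \ref{Lem:values}, $s$ is defined on all $p'$-elements. It is compatible
with conjugation, and multiplicative on $p'$-subgroups.

So the class of $\tilde G$ vanishes on $L$, and is killed by $[G:L]$. As its
order is prime to $p$, we have $\tilde G\simeq G\times\QQ/\ZZ$. Write
$s(a)=(a,\mu(a))$. The values of $\mu$ have order prime to $p$, so by Lemma
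\ref{Lem:Hall}(1) it extends to a homomorphism on $G$. Thus
$\sigma\mapsto\hat\sigma$ extends to a homomorphism $G\to\tilde G$, which means
that $\psi=0$. \qed

\medskip
Combining this with the splitting, we obtain:

\begin{theorem}\label{Th:line}
Let $G$ be a $p$-solvable group, and let $c$ be a union of conjugacy classes of
$p'$-elements which generates $G$ and is closed under inversion. For each
$b\ge0$ there is an $N$ such that the following holds. Let $n=(n_C)$ satisfy
$$n_C\ge N,\qquad |n_C-n_{C^{-1}}|\le b\qquad\text{for all classes }C\subset
c.$$
Consider the stack of connected tame $G$-coverings of $\PP^1_k$ with $n_C$
branch points in each class $C$. Then the lifting invariant is a bijection from
its irreducible components to $\Lambda_n$.

In particular, the stack is empty unless $\sum n_C\,C=0$ in $G^\ab$, and in
that case it has exactly $|H_2(G,c)_{p'}|$ components.
\end{theorem}

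{\bf Proof.} Let $\cS_n$ be the finite set of components of type $n$. Attaching
pairs makes these sets into a direct system, and translation by the invariants
of the pairs identifies the corresponding sets $\Lambda_n$. We claim that the
direct limit starting from $\cS_n$ maps bijectively to $\Lambda_n$.

Suppose $T_1,T_2\in\cS_n$ have the same invariant. By Proposition \ref{Prop:K},
$T_1\hs R=T_2\hs R$ for some $R\in\cS$. By Proposition \ref{Prop:inverse} we
may enlarge $R$ to a Harbater--Mumford component, so $T_1$ and $T_2$ agree in
the limit. Likewise any element of $\Lambda_n$ is $\inv(T)-\inv(R)$ with
$T,R\in\cS$, and we may take $R$ to be a Harbater--Mumford component. Then $T$
defines an element of the limit with the given invariant. This proves the
claim.

Let $N_0$ be given by Proposition \ref{Prop:split}. The types satisfying the
bound $b$ with all $n_C\ge N_0$ are obtained from finitely many of them by
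adding pairs. Starting from one of these, all maps in the direct system are
onto. The cardinality of $\cS_n$ is therefore non-increasing, and reaches its
minimum after finitely many pairs have been added. From there on all the maps
are bijective, and $\cS_n$ equals the limit. \qed

\section{Finite fields, and other groups}

\subsection{Counting coverings}
Let $q$ be a power of $p$. We count geometrically connected $G$-coverings over
$\FF_q$, each weighted by the inverse of the order of its automorphism group.
Write $H_2(G)[q-1]$ for the subgroup killed by $q-1$.

\begin{corollary}\label{Cor:count}\
\begin{enumerate}
\item Let $G$ be $p$-solvable and let $g$ be large. The weighted number of
\'etale $G$-coverings of smooth curves of genus $g$ over $\FF_q$ is
$$\big(\,|H_2(G)[q-1]|+O(q^{-1/2})\,\big)\,q^{3g-3}.$$
\item Let $p$ be odd. Let $G=H\rtimes\ZZ/2$ be generated by its involutions,
with $|H|$ odd, and let $n$ be large and even. The weighted number of
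$G$-coverings of $\PP^1_{\FF_q}$ with $n$ geometric branch points, all with
inertia of order $2$, is
$$\big(\,|H_2(G)[q-1]|+O(q^{-1/2})\,\big)\,q^{n}.$$
\end{enumerate}
The implied constants depend only on $G$, $p$, and $g$ or $n$.
\end{corollary}

{\bf Proof.} The stacks are smooth and defined over $\FF_p$, of dimensions
$3g-3$ and $n$. By the Lang--Weil estimate it suffices to count the components
fixed by Frobenius.

In (1), let $\alpha\in H^2(G,\ZZ/m)$ with $p\nmid m$. Then $\alpha(\iota(Y))$
is the pullback of $\alpha$ to $H^2(X,\ZZ/m)=\ZZ/m(-1)$, read with our choice
of roots of unity. Such classes $\alpha$ separate the elements of
$H_2(G)_{p'}$. So Frobenius multiplies the invariant by $q^{\pm1}$, and by
Theorem \ref{Th:genus} the fixed components correspond to $H_2(G)[q-1]$.

In (2), $G$ is solvable by the Feit--Thompson theorem, and its involutions form
one class $c$, so Theorem \ref{Th:line} applies. The group $H_2(G)$ has odd
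order, since a Sylow $2$-subgroup is cyclic. In a central extension of $G$ by a
group of odd order, each involution has a unique lift of order $2$. It follows
that $H_2(G,c)=H_2(G)$. The invariant has the form $[\sigma]^n x$, with
$\sigma\in c$ and $x\in H_2(G)_{p'}$. For $m$ prime to $2p$, the value
$\alpha(x)$ is the product of the order $2$ lifts of the branch cycles. Up to a
universal sign, this is the pullback of $\alpha$ to
$H^2(\cX,\ZZ/m)=\ZZ/m(-1)$. We conclude as before. \qed

\medskip
A covering in (2) is a hyperelliptic curve $Y/H$ together with an unramified
$H$-covering which is Galois over the line. The weighted number of such
hyperelliptic curves is asymptotic to $q^n$. So (2) computes a non-abelian
Cohen--Lenstra moment for large $q$, and the answer has the same form as in
\cite{BW,Wood2}, where $q$ is prime to $|G|$. Here $H$ may, for instance, be a
$p$-group.

\subsection{What remains}\label{Sec:questions}

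\begin{question}
Does Theorem \ref{Th:genus} hold for every finite group?
\end{question}

By Theorem \ref{Th:stable}, this is equivalent to part (1) of Proposition
\ref{Prop:split} for the empty palette. The inductive steps in its proof do not
use that $G/M$ is $p$-solvable. It is therefore enough to treat groups with no
nontrivial $p$-solvable normal subgroup.

\begin{question}
Can the bound on $|n_C-n_{C^{-1}}|$ in Theorem \ref{Th:line} be dropped?
\end{question}

Proposition \ref{Prop:K} does not need it. It enters through Case 3 of
Proposition \ref{Prop:split}, where the defect is controlled only under the
addition of handles and pairs. The same step makes our bounds ineffective: it
shows that the defect stops decreasing, but not when.

\begin{thebibliography}{99}

\bibitem{Ab} D. Abramovich, \emph{Raynaud's group-scheme and reduction of
coverings}, with an appendix by J. Lubin, arXiv:math/0304352.

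\bibitem{ACV} D. Abramovich, A. Corti and A. Vistoli, \emph{Twisted bundles and
admissible covers}, Comm. Algebra 31 (2003).

\bibitem{AR} D. Abramovich and M. Romagny, \emph{Moduli of Galois $p$-covers in
mixed characteristics}, Algebra Number Theory 6 (2012).

\bibitem{AP1} J. Achter and R. Pries, \emph{Monodromy of the $p$-rank strata of
the moduli space of curves}, Int. Math. Res. Not. (2008).

\bibitem{AP2} J. Achter and R. Pries, \emph{The $p$-rank strata of the moduli
space of hyperelliptic curves}, Adv. Math. 227 (2011).

\bibitem{BW} N. Boston and M. M. Wood, \emph{Non-abelian Cohen--Lenstra
heuristics over function fields}, Compos. Math. 153 (2017).

\bibitem{Bouw} I. Bouw, \emph{Reduction of the Hurwitz space of metacyclic
covers}, Duke Math. J. 121 (2004).

\bibitem{BoW} I. Bouw and S. Wewers, \emph{Reduction of covers and Hurwitz
spaces}, J. Reine Angew. Math. 574 (2004).

\bibitem{CHT} K. Christ, X. He and I. Tyomkin, \emph{The irreducibility of
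Hurwitz spaces and Severi varieties on toric surfaces}, preprint.

\bibitem{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space
of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem{Dress} A. Dress, \emph{Contributions to the theory of induced
representations}, in Algebraic $K$-theory II, Lecture Notes in Math. 342
(1973).

\bibitem{DT} N. Dunfield and W. Thurston, \emph{Finite covers of random
3-manifolds}, Invent. Math. 166 (2006).

\bibitem{Ek} T. Ekedahl, \emph{The action of monodromy on torsion points of
Jacobians}, in Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89
(1991).

\bibitem{FV} M. Fried and H. V\"olklein, \emph{The inverse Galois problem and
rational points on moduli spaces}, Math. Ann. 290 (1991).

\bibitem{Fulton} W. Fulton, \emph{Hurwitz schemes and irreducibility of moduli
of algebraic curves}, Ann. of Math. 90 (1969).

\bibitem{Gor} D. Gorenstein, \emph{Finite groups}, 2nd ed., Chelsea, 1980.

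\bibitem{Hip} M. Hippold, \emph{Logarithmic Hurwitz spaces in mixed and
positive characteristic with wild ramification}, arXiv:2602.16434.

\bibitem{KT} J. Koll\'ar and Z. Tian, \emph{Stable maps of curves and algebraic
equivalence of 1-cycles}, preprint (2023).

\bibitem{Liv} C. Livingston, \emph{Stabilizing surface symmetries}, Michigan
Math. J. 32 (1985).

\bibitem{Olsson} M. Olsson, \emph{(Log) twisted curves}, Compos. Math. 143
(2007).

\bibitem{PS} A. Pacheco and K. Stevenson, \emph{Finite quotients of the
algebraic fundamental group of projective curves in positive characteristic},
Pacific J. Math. 192 (2000).

\bibitem{Ray} M. Raynaud, \emph{Rev\^etements des courbes en caract\'eristique
$p>0$ et ordinarit\'e}, Compositio Math. 123 (2000).

\bibitem{Wood1} M. M. Wood, \emph{An algebraic lifting invariant of Ellenberg,
Venkatesh, and Westerland}, Res. Math. Sci. 8 (2021).

\bibitem{Wood2} M. M. Wood, \emph{Nonabelian Cohen--Lenstra moments}, Duke
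Math. J. 168 (2019).

\end{thebibliography}

\end{document}
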